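\documentclass[11pt,reqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\Pol}{\mathcal{P}}

\title{Scarcity of number fields with a small primitive Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A number field is primitive if its only proper subfield is $\Q$. When ordered by
discriminant, almost all primitive fields of degree $n$ are expected to have
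Galois group $S_n$, but the known upper bounds for the other groups are too weak
to confirm this. We show that for every primitive group of degree $n$, other than
$A_n$ and $S_n$, there are $O_n(X^{C(\log n)^3/\sqrt n})$ fields of discriminant
at most $X$, where $C$ is absolute. For infinitely many $n$ this exponent is
optimal up to the logarithmic factor. It follows that, for every sufficiently
large $n$, almost all primitive fields of degree $n$ have Galois group $A_n$ or
$S_n$. The main step is a bound on the number of fields with a given
discriminant, which comes from a multiscale analysis of Vandermonde determinants
and from Hermite interpolation with the Cayley function. We also prove the
uniform exponent conjecture over $\Q$ for all transitive groups whose alternating
composition factors have bounded degree.
\end{abstract}

\section{Introduction}
Counting number fields by discriminant is a central problem in arithmetic
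statistics. For a transitive group $G\leq S_n$, with $n\geq2$, one wants to
estimate
\begin{equation}
 N(G;X)=\#\{K:\ [K:\Q]=n,\ \mathrm{Gal}(K)=G,\ D_K\leq X\},
 \label{eq:count}
\end{equation}
where $D_K$ is the absolute value of the discriminant, $\mathrm{Gal}(K)$ is the
Galois group of the normal closure acting on the $n$ embeddings of $K$, and
fields are counted up to isomorphism. Malle~\cite{Malle} conjectured that
$N(G;X)\ll X^{1/\ind(G)+\epsilon}$, where $\ind(G)$ is the index of $G$ (see
Definition~\ref{def:index}), and that $N(S_n;X)\gg X$. The only primitive group
of index $1$ is $S_n$, so all other primitive groups should be rare.

Proving that they are rare is another matter. The known lower bounds for
$N(S_n;X)$ have exponents only slightly above $1/2$~\cite{BSW,EV}, so one needs
an upper bound for $N(G;X)$ with an exponent of about $1/2$ or less. The general
upper bounds of Schmidt~\cite{Schmidt}, Ellenberg and Venkatesh~\cite{EV},
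Couveignes~\cite{Couveignes}, and Lemke Oliver and Thorne~\cite{LOT} have
exponents $(n+2)/4$, $\exp(O(\sqrt{\log n}))$, $O((\log n)^3)$, and
$O((\log n)^2)$, respectively.

The closest work to ours is by Lemke Oliver~\cite{LO}, who studied the
\emph{uniform exponent conjecture} that the exponent can be taken to be
independent of $G$. He proved it for solvable, sporadic, and exceptional groups,
and for classical groups of bounded rank. For an arbitrary primitive
$G\neq A_n,S_n$ his exponent is $O(\log n)$. Exponents that tend to zero are
known in special cases, such as product actions and actions on
subsets~\cite{Bhargava,LO} and regular groups~\cite{LO2}, but~\cite{LO} does not
provide them for classical or affine groups. A recent preprint~\cite{UBL}, which
relies on a uniform Bombieri--Lang theorem, shows for large $n$ that $O(H^7)$
integer polynomials of height at most $H$ have a primitive group other than $A_n$
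and $S_n$. A primitive field has a defining polynomial of height
$O(D_K^{n/(2n-2)})$~\cite{Schmidt}, so that statement gives an exponent close to
$7/2$ in~\eqref{eq:count}. We make no use of it.

Here we prove that the exponent tends to zero, at the rate $n^{-1/2+o(1)}$, for
all primitive groups other than $A_n$ and $S_n$. This settles the rarity of these
groups in every sufficiently large degree. We do not reach Malle's exponent for
each individual group, and we do not show that $A_n$ is rarer than $S_n$.

Our argument has a parallel in numerical rootfinding. Noferini and
Townsend~\cite{NT} showed that pairing the derivative of the Cayley resultant
matrix with the Vandermonde vectors of a root gives the Jacobian determinant.
A resultant method therefore responds to the product of all the singular values
of the Jacobian, whereas the root responds only to the smallest. For rootfinding
this is an instability, but for counting a similar effect is useful. The ring of integers of
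$K$ has $n$ scales at infinity, its successive minima, and $n$ scales at each
ramified prime. We know little about the individual scales. However, their
product is about $D_K^{1/2}$ at infinity and about $D_K^{-1/2}$ over the ramified
primes, and a Vandermonde determinant, which essentially sees only these
products, lets them cancel. We use the identity of~\cite{NT}, in a
form with no hidden variable, to bound the precision that is needed to tell
fields apart.

Several other ingredients have a history. Invariants of $G$ were used to count
fields in~\cite{EV}, and Bhargava~\cite{Bhargava} exploited the fact that $D_K$
is very powerful when $\ind(G)$ is large. Our framework is the determinant method
of Bombieri and Pila~\cite{BP} and Heath-Brown~\cite{HB}, which Chow and
Dietmann~\cite{CD} applied to fields with even Galois group. The concentration of
weights of monomials is familiar in Diophantine approximation~\cite{FW}. The
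obstacle to combining these tools is that the cancellation described above is
lost on subvarieties. Proposition~\ref{prop:cluster} avoids this by placing many
small clusters of points in a single determinant on the whole space.

Throughout, $\Pol_t$ is the space of complex polynomials in $n$ variables of
total degree at most $t$. Norms and diameters refer to the maximum norm, and
$\log$ is the natural logarithm. The constants implied by $O$, $\ll$, and
$\asymp$ in statements about $X$, $D$, or $H$ depend only on $n$, and on
$\epsilon$ where it appears. Constants in exponents are absolute.

The main results are Theorem~\ref{thm:multiplicity} and
Theorem~\ref{thm:primitive}. The first states that, for any transitive $G$,
\[
 \#\{K:\ \mathrm{Gal}(K)=G,\ D_K=D\}\ll D^{120\sqrt\gamma\log(1/\gamma)}
 \qquad\text{if}\quad \gamma=\frac{3+\log|G|}{\ind(G)}\leq\frac14 .
\]
The second states that $N(G;X)\ll X^{C(\log n)^3/\sqrt n}$ for every primitive
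$G\neq A_n,S_n$.

Section~\ref{sec:background} collects the tools. In Section~\ref{sec:Cayley} we
use the Cayley function to separate integral points, and in
Section~\ref{sec:multiplicity} we count the fields with a given discriminant.
Section~\ref{sec:primitive} treats primitive groups, and
Section~\ref{sec:outlook} describes what remains open. Two elementary lemmas are
proved in Appendix~\ref{sec:appendix}.

\section{Background material}\label{sec:background}
We need some facts about ramification, lattices, Hilbert functions, and weights
of monomials.

\subsection{Number fields and permutation groups}
The group $G$ acts on $\C^n$ by permuting coordinates.

\begin{definition}[Index]\label{def:index}
The index of $g\in S_n$ is $\ind(g)=n-\#\{\text{cycles of }g\}$, where fixed
points count as cycles. The index $\ind(G)$ is the minimum of $\ind(g)$ over
$g\in G\setminus\{1\}$.
\end{definition}

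We call $K$ a \emph{$G$-field} if $\mathrm{Gal}(K)=G$. For each $G$-field we fix
an ordering $\sigma=(\sigma_1,\ldots,\sigma_n)$ of its embeddings into
$\overline\Q\subset\C$ on which the Galois group acts as $G$.

\begin{definition}[$G$-integral point]
A point $x\in\C^n$ is $G$-integral if its coordinates are algebraic integers and
all of its Galois conjugates lie in the orbit $Gx$.
\end{definition}

Every point of $\sigma(\OK)$ is $G$-integral. If such a point has distinct
coordinates, then its first coordinate generates $\sigma_1(K)$, so the point
determines $K$. A $G$-invariant polynomial with integer coefficients takes
integer values at $G$-integral points.

The part of $D_K$ that is composed of primes $\ell\leq n$ is
$O(1)$~\cite[Chap.~III, \S6]{Serre}. For each prime $\ell>n$ we fix an embedding
$\overline\Q\subset\overline\Q_\ell$, with valuation $v_\ell$ normalized by
$v_\ell(\ell)=1$. The next lemma describes the scales of $\OK$ at $\ell$.

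\begin{lemma}\label{lem:tame}
Let $\ell>n$ be prime. One can attach to each $G$-field $K$ an element
$g_\ell(K)\in G$, and to each $g\in G$ linear forms $\psi_1,\ldots,\psi_n$ over
$\overline\Q_\ell$ and weights $w_1,\ldots,w_n\in[0,1)$, such that:
\begin{enumerate}
\item $v_\ell(D_K)=\ind(g_\ell(K))$ and $w_1+\cdots+w_n=\ind(g)/2$;
\item the matrix of the forms is invertible, and it and its inverse have integral
entries;
\item if $g_\ell(K)=g$ and $x\in\sigma(\OK)$, then $v_\ell(\psi_j(x))\geq w_j$
for all $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $o=|G|$, which is prime to $\ell$. Let $L$ be the maximal unramified
extension of $\Q_\ell$ and let $\pi^o=\ell$. The extension $L(\pi)/L$ is cyclic
and contains every Galois extension of $L$ of degree dividing $o$. In particular,
it contains each $\sigma_j(K)$. Fix a generator $\tau$ of its Galois group, so
that $\tau\pi=\omega\pi$ for a primitive $o$th root of unity $\omega\in L$.
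Define $g_\ell(K)$ by $\tau x=g_\ell(K)x$ for $x\in\sigma(K)$. This element
generates the inertia group, and $v_\ell(D_K)=\ind(g_\ell(K))$ is the usual
formula for a tame discriminant.

On a cycle of $g$ of length $c$, the discrete Fourier transform gives $c$ forms
over $L$ that satisfy $\psi(gx)=\omega^{jo/c}\psi(x)$ for $j=0,\ldots,c-1$. We
give them the weights $j/c$, whose sum is $(c-1)/2$. This proves~(1), and~(2)
holds because $\ell\nmid c$. In~(3) we have $\tau(\psi(x))=\omega^{jo/c}\psi(x)$,
so $\psi(x)\in\pi^{jo/c}L$. If $\psi(x)\neq0$, then its valuation is nonnegative
and congruent to $j/c$ modulo $1$, and hence is at least $j/c$.
\end{proof}

\subsection{Rings of integers as lattices}
Complex conjugation acts on $\sigma(K)$ as an element $c_K\in G$ with $c_K^2=1$.
For such an element $c$, define the invertible linear map $x=A_cy$ on $\C^n$ as
follows. Put $x_j=y_j$ if $c$ fixes $j$, and put $x_j=y_j+iy_k$ and
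$x_k=y_j-iy_k$ if $c$ swaps $j<k$. Then $\Lambda_K=A_{c_K}^{-1}\sigma(\OK)$ is a
lattice in $\R^n$ of covolume $\asymp D_K^{1/2}$. Its successive minima satisfy
\begin{equation}
 \tfrac12\leq\lambda_1\leq\cdots\leq\lambda_n\ll D_K^{1/n},
 \qquad \lambda_1\cdots\lambda_n\asymp D_K^{1/2}.
 \label{eq:minima}
\end{equation}
The lower bound holds because a nonzero algebraic integer has a conjugate of
modulus at least $1$. The upper bound is~\cite[Thm.~3.1]{BSTTTZ}, and the product
formula is Minkowski's second theorem. The lattice may be very skew, but a
diagonal scaling corrects this.

\begin{lemma}\label{lem:box}
For each $G$-field $K$ there is a vector $\mu(K)=(\mu_1,\ldots,\mu_n)$ of powers
of $2$ with $1\leq\mu_j\ll D_K^{1/n}$ and $\mu_1\cdots\mu_n\asymp D_K^{1/2}$,
such that every point of $\R^n$ is within distance $O(1)$ of
$\mathrm{diag}(\mu)^{-1}\Lambda_K$.
\end{lemma}
\begin{proof}
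The proof is in Appendix~\ref{sec:appendix}.
\end{proof}

\subsection{Hilbert functions and covering numbers}

\begin{definition}[Hilbert function]
For a finite set $C\subset\R^n$, let $h_C(m)$ be the dimension of the restriction
of $\Pol_m$ to $C$. That is, $h_C(m)$ is the rank of the Vandermonde matrix of
$C$ in degree $m$.
\end{definition}

A set with a small Hilbert function is cheap to cover.

\begin{lemma}\label{lem:cover}
Let $C\subset\R^n$ be a finite set of diameter at most $r$, and let
$1\leq k\leq n$. If $h_C(m)<\binom{m+k}{k}$ and $0<r'\leq r$, then $C$ is a union
of $O_{n,m}((r/r')^{k-1})$ sets of diameter at most $r'$.
\end{lemma}
\begin{proof}
For each choice of $k$ coordinates, some nonzero real polynomial of degree at
most $m$ in those coordinates vanishes on $C$. The common zero set of these
polynomials has dimension at most $k-1$, because any $k$ coordinates are
algebraically dependent on it. Now let a real algebraic set of dimension at most
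$k-1$ be defined by polynomials of degree at most $m$. Its intersection with a
cube of side $r$ is covered by $O_{n,m}((r/r')^{k-1})$ cubes of side $r'$
(see~\cite{Wongkew} or~\cite[Chap.~5]{YC}).
\end{proof}

\subsection{Weights of monomials}
We identify the monomial $y^b=y_1^{b_1}\cdots y_n^{b_n}$ in $\Pol_t$ with the
vector $b=(b_0,\ldots,b_n)$, where $b_0=t-b_1-\cdots-b_n$. Let $M_t$ be the set
of these vectors. Invariant polynomials account for only a fraction of $\Pol_t$,
so we need to know that any such fraction of $M_t$ has nearly the average weight.

\begin{lemma}\label{lem:weights}
There is a positive multiple $t_0$ of $n$, depending only on $n$, with the
following property. Let $t\geq t_0$, and let $B\subset M_t$ satisfy
$|B|\geq|M_t|/|G|$. Let $w\in[0,1]^{n+1}$ have sum $s$, and let $0<u\leq1/2$.
Then
\[
 \left|\frac{n+1}{t|B|}\sum_{b\in B}w\cdot b-s\right|\leq us+\frac{\log(2|G|)}{u}.
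\]
\end{lemma}
\begin{proof}
The proof is in Appendix~\ref{sec:appendix}.
\end{proof}

\section{The Cayley function separates integral points}\label{sec:Cayley}
We first ask how accurately a $G$-integral point of size $H$ must be known in
order to determine it up to $O(1)$ possibilities. The answer depends on the
following quantity.

\begin{definition}[Distinguishing number]
The distinguishing number $q(G)$ is the least $q$ such that some point of
$\{1,\ldots,q\}^n$ has trivial stabilizer in $G$.
\end{definition}

An element $g$ fixes a proportion $2^{-\ind(g)}$ of $\{1,2\}^n$. The union bound,
as in~\cite{CNS}, gives
\begin{equation}
 q(G)=2\qquad\text{whenever}\quad |G|\leq2^{\ind(G)}.
 \label{eq:twoColors}
\end{equation}

\subsection{The Cayley function as a Hermite interpolation scheme}
Let $p_1,\ldots,p_n\in\Pol_q$ have Jacobian matrix $J$. For $x,z\in\C^n$ define
the divided differences
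\[
 \Delta_{ij}(x,z)=\frac{p_i(z_1,\ldots,z_{j-1},x_j,\ldots,x_n)
 -p_i(z_1,\ldots,z_j,x_{j+1},\ldots,x_n)}{x_j-z_j},
\]
and let $f_{Cayley}(x,z)=\det\Delta(x,z)$. Up to sign, this is the Cayley
function of $1,p_1,\ldots,p_n$ in the sense of~\cite{NT}. It is a polynomial of
degree at most $n(q-1)$. We have $p(x)-p(z)=\Delta(x,z)(x-z)$ and
$\Delta(z,z)=J(z)$. Hence, for common roots $z$ and $z'$ of $p_1,\ldots,p_n$,
\begin{equation}
 f_{Cayley}(z',z)=\begin{cases}\det J(z),& z'=z,\\ 0,& z'\neq z.\end{cases}
 \label{eq:pairing}
\end{equation}
This is the identity behind the instability in~\cite[Sec.~3]{NT}. In this form it
belongs to the classical theory of B\'ezoutians~\cite{SS}. It yields Hermite
interpolants of low degree.

\begin{lemma}\label{lem:Hermite}
Let $Z$ be a finite set of simple roots of $p_1=\cdots=p_n=0$, and let $m\geq1$.
The derivatives of order less than $m$ at the points of $Z$ can be prescribed
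arbitrarily by a polynomial of degree at most $n(q-1)+q(m-1)$.
\end{lemma}
\begin{proof}
Fix $z\in Z$ and $0\leq j<m$, and consider the polynomials
$f_{Cayley}(x,z)\,p_1(x)^{b_1}\cdots p_n(x)^{b_n}$ with $b_1+\cdots+b_n=j$. Their
derivatives of order less than $j$ vanish on $Z$. By~\eqref{eq:pairing}, their
derivatives of order $j$ vanish on $Z\setminus\{z\}$. Since $J(z)$ is invertible,
their Taylor terms of degree $j$ at $z$ span all the forms of degree $j$. We can
therefore match the prescribed data for $j=0,1,\ldots,m-1$ in turn.
\end{proof}

The degree of the determinant, which grows with the dimension, is paid only once.
Each further order of contact costs just $q$.

\subsection{On the number of integral points in a small set}
We now move from a grid to a general orbit, and then apply Fekete's argument on
algebraic integers in a small set~\cite{Fekete}.

\begin{proposition}\label{prop:separation}
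Let $q=q(G)$ and let $c\in G$ satisfy $c^2=1$. There is a closed polydisc $U$ of
positive radius inside the unit polydisc, with center $a\in A_c\R^n$, such that:
\begin{enumerate}
\item every point of $U$ has distinct coordinates;
\item for all sufficiently large $H$, every set of $G$-integral points in $HU$ of
diameter at most $H^{-2q}$ has $O(1)$ elements.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $E=2qn$. For $z\in\C^n$, consider the matrix that sends a polynomial in
$\Pol_{E-1}$ to its derivatives of order less than $n$ at the points $gz$,
$g\in G$. Suppose that $z\in\{1,\ldots,q\}^n$ has trivial stabilizer. Then the
points $gz$ are distinct simple roots of $p_i=(x_i-1)\cdots(x_i-q)$,
$1\leq i\leq n$. By Lemma~\ref{lem:Hermite} with $m=n$, the matrix has full row
rank. Hence one of its maximal minors is a nonzero polynomial in $z$. The product
of this minor and $\prod_{i<j}(z_i-z_j)$ cannot vanish on an open subset of
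$A_c\R^n$. We choose $a$ and $U$ so that the product has no zero on $U$. This
gives~(1).

Let $\Sigma$ be a nonempty set as in~(2), and write one of its points as $Hz$
with $z\in U$. By Cramer's rule there are polynomials
$\chi_i\in x_i^E+\Pol_{E-1}$, with coefficients $O(1)$, whose derivatives of
order less than $n$ vanish on $Gz$. Put $Q_i(x)=H^E\chi_i(x/H)$, which also lies
in $x_i^E+\Pol_{E-1}$. Taylor's theorem gives
$|Q_i|\ll H^{E-n(2q+1)}=H^{-n}$ on $G\Sigma$. Thus $|Q_i|\leq H^{-1}$ there when
$H$ is large.

Choose $s_0=O(1)$ so that any $s\geq s_0$ distinct monomials have mean degree at
least $E(nE+n+1)$. Suppose that $|\Sigma|\geq s_0$, and discard points so that
$|\Sigma|=s_0$. The set $Z=G\Sigma$ is Galois stable, and its size $s$ satisfies
$s_0\leq s\leq|G|s_0$. Select monomials greedily, in order of increasing degree,
to obtain a basis of the functions on $Z$. The corresponding Vandermonde
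determinant $V$ is a nonzero algebraic integer that is fixed up to sign by the
Galois group. Hence $|V|\geq1$.

A selected monomial $x^b$ of degree $|b|$ differs from
\[
 \prod_{i=1}^n x_i^{\,b_i-E\lfloor b_i/E\rfloor}\,Q_i(x)^{\lfloor b_i/E\rfloor}
\]
by a polynomial of lower degree, which on $Z$ is a combination of earlier
columns. We can therefore replace each column by this product without changing
$V$. On $Z$ the product has modulus at most $H^{nE+n-|b|/E}$. It follows that
$1\leq|V|\leq s!\,H^{-s}$, which is false when $H>|G|s_0$.
\end{proof}

This already gives a uniform exponent for a large class of groups.

\begin{theorem}\label{thm:uniform}
For every transitive $G\leq S_n$ we have $N(G;X)\ll X^{2q(G)+1/2}$. In
particular, if $m\geq4$ and $G$ has no composition factor $A_k$ with $k>m$, then
$N(G;X)\ll X^{97m}$.
\end{theorem}
\begin{proof}
It suffices to count the fields with a given $c_K=c$. Let $q=q(G)$ and
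$H=C_0X^{1/n}$, where $C_0=O(1)$ is large. By~\eqref{eq:minima}, the covering
radius of $\Lambda_K$ is $O(X^{1/n})$. So $\sigma(\OK)$ has $\gg H^nX^{-1/2}$
points in $HU$, and each of them determines $K$. The set $HU\cap A_c\R^n$ is a
union of $O(H^{(2q+1)n})$ sets of diameter at most $H^{-2q}$. By
Proposition~\ref{prop:separation}, the number of fields is
$\ll H^{2qn}X^{1/2}\ll X^{2q+1/2}$.

Every transitive group satisfies $q(G)\leq48|G|^{1/n}$~\cite{DHM}. Under the
hypothesis on composition factors we have
$|G|\leq m!^{(n-1)/(m-1)}\leq m^n$~\cite{Maroti}. Hence $q(G)\leq48m$.
\end{proof}

Over $\Q$, this removes the restriction on the rank of the classical composition
factors in~\cite[Cor.~1.7]{LO}. The exponent is always larger than $1$, however,
because we have not yet used the ramified primes.

\section{Few fields share a discriminant when the index is large}\label{sec:multiplicity}
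In this section we assume that
\[
 \gamma=\frac{3+\log|G|}{\ind(G)}\leq\frac14,
 \qquad\text{and we put}\qquad u=\sqrt\gamma,\quad k_0=\lceil\gamma n\rceil .
\]
Since $\ind(G)\leq n$, we have $3+\log|G|\leq k_0\leq n$ and $1/n\leq u^2/3$.
By~\eqref{eq:twoColors}, $q(G)=2$. With $t_0$ as in Lemma~\ref{lem:weights}, let
$t_j=8^jt_0$. Since $e^2<8$, we can choose an integer $j_*$ such that
\begin{equation}
 (8/e^2)^{j_*}>n!\binom{t_0+n}{n}.
 \label{eq:jstar}
\end{equation}
Put $d_0=nj_*t_{j_*}$. The numbers $t_j$, $j_*$, and $d_0$ do not depend on any
field.

\subsection{A common box for many fields}
Fix a large integer $D$.

\begin{definition}[Type]
The type of a $G$-field $K$ with $D_K=D$ consists of $c_K$, the vector $\mu(K)$,
and the elements $g_\ell(K)$ for the primes $\ell>n$ that divide $D$.
\end{definition}

If $D$ has $\nu$ distinct prime factors, then the number of types is
$\ll(\log D)^n|G|^{\nu}\ll D^\epsilon$. We fix one type
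$(c,\mu,(g_\ell))$ that occurs. We take $a$ and $U$ from
Proposition~\ref{prop:separation}, and for $H\geq1$ we introduce the coordinates
\[
 x(y)=Ha+A_c\,\mathrm{diag}(\mu)\,y .
\]

\begin{lemma}\label{lem:grid}
There is a $T=O(1)$, independent of $H$, with the following property. For every
field $K$ of the given type and every nonzero $F\in\Pol_{d_0}$, there is a point
$y\in[-T,T]^n$ with $x(y)\in\sigma(\OK)$ and $F(y)\neq0$.
\end{lemma}
\begin{proof}
The points $y$ with $x(y)\in\sigma(\OK)$ form a translate of a lattice in $\R^n$.
By Lemma~\ref{lem:box}, its covering radius is at most $R=O(1)$. Choose points
$y^{(0)},y^{(1)},\ldots,y^{(n)}$ of this translate within distance $R$ of
$0,4nRe_1,\ldots,4nRe_n$, where the $e_j$ are the coordinate vectors. The
differences $y^{(j)}-y^{(0)}$ form a strictly diagonally dominant matrix, so they
are linearly independent. Hence $F$ does not vanish on the whole grid
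$y^{(0)}+\sum_j i_j(y^{(j)}-y^{(0)})$, $0\leq i_j\leq d_0$. This grid lies in a
cube of size $O(1)$.
\end{proof}

Now set $H=C_1D^{1/n}$, where $C_1=O(1)$ is so large that $\mu_j\leq H$ for all
$j$ and $x(y)\in HU$ for all $y\in[-T,T]^n$. Define the finite set
\[
 S=\{y\in[-T,T]^n:\ x(y)\in\sigma(\OK)\text{ for some $K$ of the given type}\}.
\]
Each point of $S$ determines its field. Thus, by Lemma~\ref{lem:grid},
\begin{equation}
 \#\{\text{fields of the given type}\}\leq\#\{y\in S:\ F(y)\neq0\}
 \qquad\text{for every nonzero }F\in\Pol_{d_0}.
 \label{eq:reduction}
\end{equation}

\subsection{On the Vandermonde determinant of the invariants}
Let $t\in\{t_1,\ldots,t_{j_*}\}$, and let $f_1,\ldots,f_N$ be the sums of the
$G$-orbits of monomials in $\Pol_t$. They are linearly independent invariants
with integer coefficients, and $N\geq|M_t|/|G|$. In the next proposition the
scales at infinity cancel against those at the ramified primes.

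\begin{proposition}\label{prop:determinant}
Let $y^{(1)},\ldots,y^{(N)}\in S$, and suppose that
$V=\det\bigl(f_j(x(y^{(i)}))\bigr)_{i,j}$ is nonzero. Then there is a set
$B\subset M_t$ of $N$ monomials such that
\[
 \Bigl|\det\bigl((y^{(i)})^b\bigr)_{1\leq i\leq N,\ b\in B}\Bigr|\gg D^{-4utN/n}.
\]
\end{proposition}
\begin{proof}
Write $\theta=tN/(n+1)$. Since $\log(2|G|)\leq u^2\ind(G)$,
Lemma~\ref{lem:weights} gives
\begin{equation}
 \Bigl|\sum_{b\in B}w\cdot b-\theta s\Bigr|\leq\theta u\,(s+\ind(G))
 \label{eq:concentration}
\end{equation}
for every $B\subset M_t$ with $|B|=N$ and every $w\in[0,1]^{n+1}$ with sum $s$.

We first bound the integer $V$ from below. Let $\ell>n$ divide $D$. Then
$g_\ell\neq1$, so $v_\ell(D)\geq\ind(G)$. Take the forms and weights that
Lemma~\ref{lem:tame} attaches to $g_\ell$, and put $w_0=0$, so that
$s=v_\ell(D)/2$. Each $f_j$ is a combination of the monomials $\psi^b$,
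$b\in M_t$, with integral coefficients. Moreover,
$v_\ell(\psi^b(x(y)))\geq w\cdot b$ for every $y\in S$. The Cauchy--Binet formula
and~\eqref{eq:concentration} give
\[
 v_\ell(V)\geq\min_{|B|=N}\sum_{b\in B}w\cdot b
 \geq\theta\left(\tfrac12-2u\right)v_\ell(D).
\]
The primes $\ell\leq n$ contribute $O(1)$ to $D$, and therefore
\begin{equation}
 |V|\gg D^{\theta(1/2-2u)}.
 \label{eq:lower}
\end{equation}

For the upper bound put $\mu_0=H$. The coefficient of $y^b$ in $f_j(x(y))$ is
$O(\mu_0^{b_0}\mu_1^{b_1}\cdots\mu_n^{b_n})=O(H^{w\cdot b})$, where now
$w_j=\log\mu_j/\log H\in[0,1]$. The sum of these weights satisfies
$s\log H=(\frac12+\frac1n)\log D+O(1)$. By~\eqref{eq:concentration} and
$\ind(G)\leq n$, for $|B|=N$ we have
\[
 \log H\sum_{b\in B}w\cdot b
 \leq\theta\left[(1+u)\left(\tfrac12+\tfrac1n\right)+u\right]\log D+O(1)
 \leq\theta\left(\tfrac12+2u\right)\log D+O(1).
\]
Here we used $(1+u)/n\leq u/4$. A second application of the Cauchy--Binet formula
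gives
\[
 |V|\ll D^{\theta(1/2+2u)}\max_{|B|=N}\bigl|\det\bigl((y^{(i)})^b\bigr)\bigr| .
\]
Comparing this with~\eqref{eq:lower} proves the claim, since $\theta\leq tN/n$.
\end{proof}

\subsection{The structure of small clusters}
A single small cluster of points of $S$ may lie on a subvariety, in which case it
supports no nonzero determinant. To get around this we collect many clusters, one
after another, until together they support one. The counting
inequality~\eqref{eq:sumset} below is a linear algebra analogue of the reverse
Khovanskii--Teissier inequality~\cite{LX}. Put
\[
 r_k=D^{-65u/k},\qquad k_0\leq k\leq n .
\]

\begin{proposition}\label{prop:cluster}
Let $D$ be sufficiently large in terms of $n$. For $k_0\leq k\leq n$ and
$1\leq j\leq j_*$ there is a nonzero $F_{k,j}\in\Pol_{t_j}$ with the following
property. If $C\subset S$ has diameter at most $r_k$ and contains no zero of
$F_{k,j}$, then
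\[
 h_C(kt_j/n)\leq e^{2k}\,h_C(kt_{j-1}/n).
\]
\end{proposition}
\begin{proof}
Write $t=t_j$ and $m=kt/n$, so that $m/8=kt_{j-1}/n$ is an integer. Suppose that
no such polynomial exists. Then, for every nonzero $F\in\Pol_t$, there is a set
$C\subset S$ of diameter at most $r_k$ that contains no zero of $F$ and satisfies
\begin{equation}
 h_C(m)>e^{2k}h_C(m/8).
 \label{eq:growth}
\end{equation}
In particular, $C$ is nonempty.

Let $W\subset\Pol_t$ be the $N$-dimensional span of the polynomials $f_i(x(y))$.
Choose a nonzero $\varphi_1\in W$ and a set $C_1$ as above for $F=\varphi_1$.
Given $C_1,\ldots,C_{i-1}$, choose a nonzero $\varphi_i\in W$ that vanishes on
all of them, and a set $C_i$ as above for $F=\varphi_i$. Each step lowers the
dimension of the subspace of $W$ that vanishes on the chosen sets. The process
therefore stops, and then no nonzero element of $W$ vanishes on $\bigcup_iC_i$.

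For each $i$ choose a subspace $Y_i\subset\Pol_m$ of dimension $h_{C_i}(m)$ that
restricts injectively to $C_i$. We claim that the sum of the spaces
$\varphi_iY_i\subset\Pol_{t+m}$ is direct. Suppose that
$\sum_i\varphi_i\eta_i=0$ with $\eta_i\in Y_i$. On $C_1$ the polynomial
$\varphi_1$ has no zero and all the later $\varphi_i$ vanish, so $\eta_1=0$.
Restricting to $C_2,C_3,\ldots$ in turn shows that every $\eta_i$ is zero. Hence
\begin{equation}
 \sum_ih_{C_i}(m)\leq\dim\Pol_{t+m}
 \leq\left(1+\frac mt\right)^n\dim\Pol_t\leq e^k|G|N .
 \label{eq:sumset}
\end{equation}
Since $e^k\geq2|G|$, it follows from~\eqref{eq:growth} that
\begin{equation}
 \sum_ih_{C_i}(m/8)<N/2 .
 \label{eq:lowRank}
\end{equation}

Now choose $N$ points of $\bigcup_iC_i$ at which the determinant $V$ of
Proposition~\ref{prop:determinant} is nonzero. Let $B\subset M_t$ be any set of
$N$ monomials, and form the Vandermonde matrix of these points and monomials. In
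the rows that belong to $C_i$, replace each monomial by its Taylor polynomial of
degree $m/8$ about a fixed point of $C_i$. This changes each entry by
$O(r_k^{m/8})$. The new matrix has entries $O(1)$, and by~\eqref{eq:lowRank} its
rank is less than $N/2$. By multilinearity in the columns, the original
Vandermonde determinant is
\[
 \ll r_k^{(m/8)(N/2)}=D^{-(65/16)utN/n}.
\]
This holds for every $B$. Since $65/16>4$, it contradicts
Proposition~\ref{prop:determinant} when $D$ is large.
\end{proof}

Thus, away from one hypersurface, the dimension of $S$ drops below $k$ at the
scale $r_k$. It remains to multiply the covering numbers over all the scales.

\begin{theorem}\label{thm:multiplicity}
Let $G\leq S_n$ be transitive with $\gamma=(3+\log|G|)/\ind(G)\leq1/4$, and put
$\delta=120\sqrt\gamma\log(1/\gamma)$. Then the number of $G$-fields with $D_K=D$
is $O(D^\delta)$, and
\[
 N(G;X)\ll X^{1/\ind(G)+\delta}.
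\]
\end{theorem}
\begin{proof}
By Hermite's finiteness theorem we may assume that $D$ is large. Fix a type. Let
$F\in\Pol_{d_0}$ be the product of all the polynomials $F_{k,j}$, and let
$S'=\{y\in S:F(y)\neq0\}$. Suppose that $k_0\leq k\leq n$ and that $C\subset S'$
has diameter at most $r_k$. Put $m=kt_{j_*}/n$, so that $m\geq8^{j_*}$. Applying
Proposition~\ref{prop:cluster} for $j=1,\ldots,j_*$, and then~\eqref{eq:jstar},
we obtain
\[
 h_C(m)\leq e^{2kj_*}\binom{t_0+n}{n}<\frac{8^{kj_*}}{k!}\leq\binom{m+k}{k}.
\]
By Lemma~\ref{lem:cover}, for any $0<r'\leq r_k$ the set $C$ is a union of
$O((r_k/r')^{k-1})$ sets of diameter at most $r'$.

Split $S'$ into $O(r_n^{-n})$ sets of diameter at most $r_n$. For
$k=n,\ldots,k_0+1$ in turn, split each set using $r'=r_{k-1}$. Finally, split
once more using $k=k_0$ and $r'=r_{k_0}H^{-5}/2$. The map $y\mapsto x(y)$ expands
distances by a factor of at most $2H$. It therefore sends each final set to a set
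of $G$-integral points in $HU$ of diameter at most $H^{-4}$. Since $q(G)=2$,
Proposition~\ref{prop:separation} shows that such a set has $O(1)$ elements.
Hence
\[
 |S'|\ll r_n^{-n}\,H^{5(k_0-1)}\prod_{k=k_0+1}^n\left(\frac{r_k}{r_{k-1}}\right)^{k-1}
 =H^{5(k_0-1)}\,r_{k_0}^{-k_0}\prod_{k=k_0+1}^nr_k^{-1}
 \ll D^{5\gamma+65u(1+\log(1/\gamma))}.
\]
In the last step we used $k_0-1\leq\gamma n$ and
$\sum_{k=k_0+1}^n1/k\leq\log(n/k_0)\leq\log(1/\gamma)$. For $\gamma\leq1/4$ the
exponent is at most $115\sqrt\gamma\log(1/\gamma)$. The first claim now follows
from~\eqref{eq:reduction}, because there are $O(D^\epsilon)$ types.

By Lemma~\ref{lem:tame}, $D_K$ is the product of an integer of size $O(1)$ and an
integer in which every prime factor has exponent at least $\ind(G)$. There are
$O(X^{1/\ind(G)})$ such products up to $X$~\cite{ES}. This gives the second
claim.
\end{proof}

Theorem~\ref{thm:multiplicity} is Malle's upper bound with $\delta$ in place of
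$\epsilon$. It does not require $G$ to be primitive, and its proof does not use
the classification of finite simple groups.

\begin{example}
Let $G=\mathrm{GL}_m(\mathbb F_2)$ act on the $n=2^m-1$ nonzero vectors. Then
$\log|G|\leq m^2$ and $\ind(G)=2^{m-2}$. The exponent in~\cite[Thm.~1.1]{LO}
grows linearly with $m$. For large $m$, Theorem~\ref{thm:multiplicity} gives the
exponent $O(m^22^{-m/2})$. The conjectured exponent is $2^{2-m}$.
\end{example}

\section{Almost all primitive fields of large degree are alternating or symmetric}\label{sec:primitive}
A primitive group of degree $n$ is a \emph{Cameron group} if
$A_m^r\leq G\leq S_m\wr S_r$, acting on the $n=\binom mk^r$ ordered $r$-tuples of
$k$-subsets of $\{1,\ldots,m\}$. We use two consequences of the classification of
finite simple groups. Let $G$ be primitive and not a Cameron group. Then
$|G|<n^{1+\log_2n}$, unless $G$ is one of four Mathieu groups~\cite{Maroti}.
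Moreover, every nonidentity element of $G$ moves at least $n/3$
points~\cite{LS}.

\begin{theorem}\label{thm:primitive}
There is an absolute constant $C$ such that, for every primitive group
$G\leq S_n$ other than $A_n$ and $S_n$,
\[
 N(G;X)\ll X^{C(\log n)^3/\sqrt n}.
\]
\end{theorem}
\begin{proof}
For Cameron groups with $m\geq9$ this bound is contained in~\cite[Thm.~1.6]{LO},
which builds on~\cite[Thm.~23]{Bhargava}.

A Cameron group with $m\leq8$ has order at most $(8!)^rr!$, where
$r\leq\log_2n$. Its nonidentity elements move at least $n/35$ points. Indeed, an
element that permutes the $r$ coordinates nontrivially fixes at most half of the
points. Any other nonidentity element moves at least $2$ of the at most $70$
values of some coordinate.

The index of a permutation is at least half the number of points that it moves.
Hence every group that remains satisfies $\log|G|\leq C'(\log n)^2$ and
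$\ind(G)\geq n/70$, with $C'$ absolute. This gives
$3/n\leq\gamma\leq C''(\log n)^2/n$. For $n$ larger than an absolute constant,
Theorem~\ref{thm:multiplicity} applies and gives the exponent
$O((\log n)^2/\sqrt n)$. For the finitely many smaller $n$ we use Schmidt's bound
$N(G;X)\ll X^{(n+2)/4}$~\cite{Schmidt} and enlarge $C$.
\end{proof}

A field is primitive exactly when its Galois group is. Bhargava, Shankar, and
Wang~\cite{BSW} proved that $N(S_n;X)\gg X^{1/2+1/n}$ for $n\geq3$. There are
finitely many groups of each degree, so summing Theorem~\ref{thm:primitive} over
$G$ gives the following result.

\begin{corollary}\label{cor:almostAll}
There is an absolute constant $n_0$ such that the following holds for every
$n\geq n_0$. Among the primitive number fields of degree $n$ with $D_K\leq X$,
the proportion whose Galois group is neither $A_n$ nor $S_n$ is $O(X^{-1/4})$ as
$X\to\infty$. If $n$ is prime, then the same holds among all number fields of
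degree $n$.
\end{corollary}

The factor $1/\sqrt n$ in Theorem~\ref{thm:primitive} cannot be improved.

\begin{example}
Let $m\geq5$, and let $G=S_m$ act on the $n=\binom m2$ pairs. This action is
primitive. The normal closure of an $S_m$-field $K'$ of degree $m$ contains a
$G$-field $K$, and $K$ determines $K'$ up to $O(1)$ choices. A permutation
$g\in S_m$ is a product of $\ind(g)$ transpositions, and each of these acts on
pairs as a product of $m-2$ transpositions. The tame discriminant formula
therefore gives $D_K\ll D_{K'}^{m-2}$. By~\cite{BSW},
\[
 N(G;X)\gg X^{1/(2m-4)}\geq X^{1/\sqrt{8n}}
\]
for large $X$. Thus, for these degrees, the largest growth exponent among the
primitive groups other than $A_n$ and $S_n$ is $n^{-1/2+o(1)}$.
\end{example}

\section{Future outlook}\label{sec:outlook}
For a primitive group that is not a Cameron group, Malle's conjecture predicts an
exponent of order $1/n$, whereas we obtain roughly its square root. The loss
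comes from Lemma~\ref{lem:weights}, where we allow the invariants to occupy the
least favorable part of $M_t$. Closing the gap by this method would seem to
require finer information on how invariants vanish along the fixed spaces of the
elements of $G$.

The group $A_n$ has index $2$, so Theorem~\ref{thm:multiplicity} does not apply
to it, and we cannot remove it from Corollary~\ref{cor:almostAll}. We have also
worked only over $\Q$, and we have made no attempt to optimize the constant $120$
or the threshold $n_0$, which is very large. It would be valuable to have a
version of Theorem~\ref{thm:multiplicity} that is uniform in the base field,
since it could then be applied to each step of a tower of primitive extensions.

\appendix
\section{Diagonal scaling of lattices and concentration of weights}\label{sec:appendix}
Here we supply the two proofs that were postponed in
Section~\ref{sec:background}. The first is Gaussian elimination with partial
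pivoting.

\begin{proof}[Proof of Lemma~\ref{lem:box}]
Choose linearly independent $v_1,\ldots,v_n\in\Lambda_K$ with $|v_i|=\lambda_i$,
and let $E_i$ be the real span of $v_1,\ldots,v_i$. We construct vectors
$z_i\in E_i$ and distinct pivots $\rho(i)\in\{1,\ldots,n\}$ in turn. Since
$\dim E_i=i$, some nonzero vector in $E_i$ vanishes in the coordinates
$\rho(1),\ldots,\rho(i-1)$. Let $\rho(i)$ be the position of an entry of largest
modulus, and scale the vector so that this entry is $1$. Call the result $z_i$.
Then $z_1,\ldots,z_i$ is a basis of $E_i$. By forward substitution, the
coefficients of any $y\in E_i$ in this basis are at most $2^n|y|$ in modulus.

Let $\mu_{\rho(i)}$ be the least power of $2$ that is at least $2\lambda_i$. The
stated bounds on $\mu$ follow from~\eqref{eq:minima}. Put
$|y|_*=\max_j|y_j|/\mu_j$. The vector $z_i$ is supported on the coordinates
$\rho(j)$ with $j\geq i$, so $|z_i|_*\leq1/\lambda_i$.

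We show by induction on $i$ that every $y\in E_i$ is within $O(1)$ of
$\Lambda_K$ in the norm $|\cdot|_*$. This is trivial for $E_0=\{0\}$. For
$i\geq1$, subtract an integer combination of $v_1,\ldots,v_i$ to arrange that
$|y|\leq n\lambda_i$. Then $y=y'+\beta z_i$ with $y'\in E_{i-1}$ and
$|\beta|\leq2^nn\lambda_i$. We have $|\beta z_i|_*\leq2^nn$, and the induction
hypothesis applies to $y'$. The case $i=n$ is the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $Z_0,\ldots,Z_n$ be independent exponential random variables of mean $1$, and
let $\Gamma$ be their sum. The vector $\xi=Z/\Gamma$ is uniformly distributed on
the standard simplex and is independent of $\Gamma$. Hence
$\mathbb E[Z\mid\xi]=(n+1)\xi$. For $|v|\leq1/2$, Jensen's inequality gives
\[
 \mathbb E\,e^{v(n+1)w\cdot\xi}\leq\mathbb E\,e^{v\,w\cdot Z}
 =\prod_{j=0}^n(1-vw_j)^{-1}\leq e^{vs+v^2s}.
\]
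Here we used $-\log(1-z)\leq z+z^2$ for $|z|\leq1/2$, and $w_j^2\leq w_j$.

As $t\to\infty$, the points $b/t$ with $b\in M_t$ become equidistributed in the
simplex. The functions $\xi\mapsto e^{v(n+1)w\cdot\xi}$, for $|v|\leq1/2$ and
$w\in[0,1]^{n+1}$, are equicontinuous and uniformly bounded away from $0$ and
$\infty$. So there is a $t_0$, depending only on $n$, such that for $t\geq t_0$
\[
 \frac1{|M_t|}\sum_{b\in M_t}e^{v(n+1)w\cdot b/t}\leq2e^{vs+v^2s}.
\]
We may take $t_0$ to be a multiple of $n$. Let $\bar s$ be the mean of
$(n+1)w\cdot b/t$ over $B$. Jensen's inequality on $B$, together with
$|B|\geq|M_t|/|G|$, gives $e^{v\bar s}\leq2|G|e^{vs+v^2s}$. Taking logarithms,
with $v=u$ and with $v=-u$, completes the proof.
\end{proof}

\end{document}
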